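\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\tr}{tr}

\title[Zeros of multiplicity less than the degree]{Zeros of automorphic $L$-functions of multiplicity less than the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\pi$ be a cuspidal automorphic representation of $\GL_n$ over $\mathbb{Q}$ with $n\ge2$. Assuming the generalized Riemann hypothesis for $L(s,\pi)$, we prove that a positive proportion of its zeros, independent of $\pi$ and $n$, have multiplicity at most $n-1$. When $n$ is large, we obtain a positive proportion of such zeros with no hypothesis. We also show, on the generalized Riemann hypothesis, that a positive proportion of the zeros of the Dirichlet twists of any cusp form on $\GL_4$ are simple.
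\end{abstract}
\maketitle

\section{Introduction}

Let $n\ge2$, and let $\mathcal{A}_n$ be the set of cuspidal automorphic representations of $\GL_n$ over $\mathbb{Q}$ with unitary central character. For $\pi\in\mathcal{A}_n$ the standard $L$-function $L(s,\pi)$ is entire, has an Euler product of degree $n$, and satisfies a functional equation with critical line $\Re(s)=\frac12$. We write its non-trivial zeros as $\frac12+i\gamma$ and denote their multiplicities by $m_\gamma$. The generalized Riemann hypothesis (GRH) says that every $\gamma$ is real. Put
\[
N_\pi(T)=\sum_{0<\Re(\gamma)\le T}m_\gamma\sim\frac{n}{2\pi}T\log T
\quad\text{and}\quad
N^{<}_\pi(T)=\sum_{\substack{0<\Re(\gamma)\le T\\ m_\gamma<n}}m_\gamma .
\]

All but finitely many of the zeros are expected to be simple. On GRH, the pair correlation method of Montgomery \cite{Mo2}, extended to $\GL_n$ by Rudnick and Sarnak \cite{RS}, gives
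\begin{equation}\label{montgomery}
\sum_{0<\gamma\le T}m_\gamma^2\le\Big(n+\frac1{3n}+o(1)\Big)N_\pi(T).
\end{equation}
Hence a positive proportion of the zeros have multiplicity at most $n$. This leaves open the possibility that $L(s,\pi)$, like $\zeta(s)^n$, vanishes to order at least $n$ at each of its zeros. In degree two, excluding this possibility is the problem of simple zeros of modular $L$-functions. There Milinovich and Ng \cite{MN} proved on GRH that $N_\pi^<(T)\gg T(\log T)^{-\varepsilon}$ for holomorphic newforms. We exclude it in every degree, with a bound of the correct order of magnitude.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $n\ge2$, let $\pi\in\mathcal{A}_n$, and assume GRH for $L(s,\pi)$. Then
\[
N_\pi^<(T)\ge c\,N_\pi(T)
\]
when $T$ is sufficiently large.
\end{theorem}

For $n=2$ the zeros counted here are simple. Our main interest is in $n\ge3$, where we know of no earlier proof, even on GRH, that $N_\pi^<(T)$ is unbounded. For example, on GRH a positive proportion of the zeros of a cuspidal symmetric square $L$-function are simple or double. In large degree no hypothesis is needed.

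\begin{theorem}\label{uncond}
There are absolute constants $n_0$ and $c>0$ such that, for $n\ge n_0$, $\pi\in\mathcal{A}_n$, and sufficiently large $T$, the function $L(s,\pi)$ has at least $cn^{-1}T\log T$ distinct zeros with $0<\Re(\gamma)\le T$ and $m_\gamma\le n-1$.
\end{theorem}

An average over twists halves the bound for the multiplicity, and this produces simple zeros in degree four.

\begin{theorem}\label{twists}
Let $n\ge3$ and $\pi\in\mathcal{A}_n$, and assume GRH for $L(s,\pi\otimes\chi)$ for all primitive Dirichlet characters $\chi$. Let $M(\chi)$ be the number of zeros of $L(s,\pi\otimes\chi)$ with $0<\gamma\le1$ and $m_\gamma<n/2$. Then, for large $Q$,
\[
\sum_{q\le Q}\ \sum_{\substack{\chi\bmod q\\ \text{primitive}}}M(\chi)\gg_\pi Q^2\log Q .
\]
In particular, when $n=4$, a positive proportion of the zeros of these twists with $0<\gamma\le 1$ are simple.
\end{theorem}

For odd $n$ the conclusion of Theorem \ref{twists} is within reach of the analogue of \eqref{montgomery}. For even $n$ it is not.

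\subsection{Counting zeros of small multiplicity}

Conrey and Ghosh \cite{CG} showed that the $L$-function of Ramanujan's $\Delta$ has infinitely many simple zeros, and Booker \cite{B} proved this for every holomorphic newform. Quantitative forms of these unconditional results are given in \cite{BMN,dF,PC}; the last of these finds $\Omega(T^{4/35-\varepsilon})$ simple zeros for arbitrary level. These arguments depend on additive twists for $\GL_2$. The argument of \cite{MN} depends on an approximate functional equation of length about $T$. Both tools are special to degree two.

Gon\c{c}alves, de Laat, and Leijenhorst \cite{GLL} combined higher correlations with semidefinite programming. For $n=2$ they found on GRH that at least $29.97\%$ of the zeros have multiplicity at most two, and they showed that their method gives no simple zeros. Levinson's method has been applied to Dirichlet twists in degree at most three in \cite{CIS2} and \cite{CKLT}.

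We borrow several ideas. Montgomery and Odlyzko \cite{MO} weighted a count of zeros by a Dirichlet polynomial, and Conrey, Ghosh, and Gonek \cite{CGG} took its coefficients from a real power of $\zeta(s)$. Inoue \cite{In} recently combined such weights with pair correlation to study gaps between zeros of $\zeta(s)$, and Xu \cite{Xu} combined pair correlation with mollifiers. Our treatment of zeros off the critical line starts from the work of Alp\"oge and Furman \cite{AF} on the signature of Weil's Hermitian form (see also \cite{Bo,La}). For the twists we use the divisor switching of Conrey, Iwaniec, and Soundararajan \cite{CIS1}, in the manner of \cite{CLLR}.

\subsection{Auxiliary theorems}

It is convenient to view the zeros near a random height as a random measure. Suppose that for each large $X$ we are given a random, positive, locally finite, purely atomic measure $\nu$ on $\R$, and write $\nu(\phi)=\int\phi\,d\nu$. We call this family \emph{admissible of density $\lambda$} if it has the following two properties.
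\begin{enumerate}
\item[(A1)] For each $r\in\mathbb{N}$ we have $\E\,\nu([x,x+1])^r\ll(1+|x|)^r$, uniformly in $x$ and $X$.
\item[(A2)] If $\phi_1,\dots,\phi_r$ are real Schwartz functions, $\widehat\phi_i$ is supported in $[-c_i,c_i]$, and $c_1+\dots+c_r<2$, then
\[
\lim_{X\to\infty}\E\prod_{i=1}^r\big(\nu(\phi_i)-\lambda\widehat\phi_i(0)\big)=\sum\ \prod_{\{i,j\}}\int_\R|\xi|\,\widehat\phi_i(\xi)\widehat\phi_j(-\xi)\,d\xi ,
\]
where the sum is over the partitions of $\{1,\dots,r\}$ into pairs $\{i,j\}$.
\end{enumerate}
Property (A2) is the Gaussian form of the Rudnick--Sarnak correlations; compare \cite{HR}. The central result of the article is the following.

\begin{theorem}\label{atoms}
Let $\lambda>1$. There are a constant $c_\lambda>0$ and a Schwartz function $W\ge0$, with $\int W=1$ and $\widehat W$ supported in $[-\frac12,\frac12]$, such that every admissible family of density $\lambda$ satisfies
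\[
\liminf_{X\to\infty}\ \E\sum_{x:\ \nu(\{x\})<\lambda}W(x)\,\nu(\{x\})\ge c_\lambda .
\]
\end{theorem}

We apply it in two settings. Fix a Schwartz function $w\ge0$ with $\int w=1$ and $\widehat w$ compactly supported, and a non-zero smooth function $V\ge0$ supported in $[\frac12,1]$.
\begin{enumerate}
\item[(I)] Let $X=T$, let $\chi$ be trivial, and let $t$ have density $w(t/T)/T$.
\item[(II)] Let $X=Q^2$. Choose $q$ with probability proportional to $V(q/Q)$, choose $\chi$ uniformly among all characters modulo $q$, and independently let $t$ have density $w(t)$.
\end{enumerate}
Let $\chi^*$ be the primitive character that induces $\chi$, and put $\Lc=\frac1{2\pi}\log X$. In setting (II), a given primitive character of conductor $f$ occurs as $\chi^*$ with probability
\begin{equation}\label{prob}
\ll\frac1Q\sum_{Q/2\le kf\le Q}\frac1{\varphi(k)\varphi(f)}\ll\frac1{Q\varphi(f)} .
\end{equation}

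\begin{proposition}\label{admissible}
Let $\pi\in\mathcal{A}_n$. Assume GRH for $L(s,\pi)$ in setting \textup{(I)}, and for all its Dirichlet twists in setting \textup{(II)}. Then the measures
\[
\nu=\sum_\gamma m_\gamma\,\delta_{(\gamma-t)\Lc},
\]
formed from the zeros of $L(s,\pi\otimes\chi^*)$, are admissible of density $n$ in setting \textup{(I)} and of density $n/2$ in setting \textup{(II)}.
\end{proposition}

Large degrees are treated by a separate argument.

\begin{theorem}\label{large}
There are absolute constants $n_0$ and $c>0$ such that the following hold for $n\ge n_0$, $\pi\in\mathcal{A}_n$, and sufficiently large $T$.
\begin{enumerate}
\item[\textup{(i)}] There are at least $cn^{-1}T\log T$ distinct zeros with $T\le\Re(\gamma)\le2T$ and $m_\gamma<n$.
\item[\textup{(ii)}] On GRH for $L(s,\pi)$, their multiplicities add up to at least $cnT\log T$.
\end{enumerate}
\end{theorem}

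\subsection{The proofs of Theorems \ref{main}, \ref{uncond}, and \ref{twists}}

Theorem \ref{uncond} follows at once from Theorem \ref{large}(i). We now deduce the other two.

\begin{proof}[Proof of Theorem \ref{main}]
Theorem \ref{large}(ii) covers all but finitely many $n$, so it suffices to obtain a constant depending only on $n$. Apply Theorem \ref{atoms} in setting (I), with $\lambda=n$. By (A2) we have $\lim\E\,\nu(W)^2\le\lambda^2+1$. Choose $w$ so that its mass outside $[\frac13,\frac23]$ is at most $c_\lambda^2/(4\lambda^2+4)$. By Cauchy's inequality, the event $t\notin[T/3,2T/3]$ contributes at most $c_\lambda/2+o(1)$ to the expectation in Theorem \ref{atoms}. Therefore
\[
\sum_{m_\gamma<n}m_\gamma\int_{T/3}^{2T/3}W\big((\gamma-t)\Lc\big)\,w\Big(\frac tT\Big)\frac{dt}T\ge\frac{c_\lambda}2-o(1).
\]
The zeros outside $(0,T]$ contribute $o(1)$, and each integral is at most $\|w\|_\infty/(T\Lc)$. Hence $N_\pi^<(T)\gg_n T\log T$.
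\end{proof}

\begin{proof}[Proof of Theorem \ref{twists}]
The same argument in setting (II), with $\lambda=n/2>1$, gives $\E M(\chi^*)\gg\log Q$. We always have $M(\chi^*)\ll\log Q$. Since $\sum_{f\le Q}\varphi(f)^{-1/2}\ll Q^{1/2}$, it follows from \eqref{prob} that the conductor $f$ of $\chi^*$ satisfies $\varphi(f)<\eta Q$ with probability $O(\eta^{1/2})$. For small fixed $\eta$ we may therefore discard these characters. Each remaining character occurs with probability $O(Q^{-2})$, and the theorem follows.
\end{proof}

\noindent{\sc Remarks.}

\noindent{\it 1.} The term $1/(3n)$ in \eqref{montgomery} is an obstacle because Montgomery's argument discards the pairs of distinct zeros. We use a kernel for which nothing is discarded when the $L$-function is a perfect $n$th power. To see which kernel this should be, let $P$ be a polynomial of degree $nK$ with $P(0)=1$, and let $A(u,v)$ be the coefficient of $z^K$ in
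\[
\frac{P(z)^{1/n}}{(1-z/u)(1-z/v)} .
\]
If $P$ is an $n$th power and $u\ne v$ are roots, this function is a polynomial of degree $K-2$, so $A(u,v)=0$. Moreover $A$ involves only the first $K$ coefficients of $P$, and these correspond to Dirichlet polynomials of length at most $T$. For a cuspidal $L$-function, the inequality that would follow from $m_\gamma\ge n$ then fails by a positive multiple of $1-n^{-2}$; see \eqref{negative}.

\smallskip

\noindent{\it 2.} These results fall short of the simplicity conjecture in three ways. We do not find a simple zero of an individual $L$-function of degree $n\ge3$. We do not remove GRH for $n<n_0$. Finally, we have not computed $c$ or $n_0$.

\subsection{Conventions and notation}
Sums over $\gamma$ run over distinct zeros. We write $e(x)=e^{2\pi ix}$ and $\widehat\phi(\xi)=\int\phi(x)e(-x\xi)\,dx$. The letter $p$ denotes a prime, $\varphi$ is Euler's function, and $*$ is convolution on $\R$. Implied constants may depend on $\pi$ and on fixed test functions, except in \S6.

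\subsection{Organization of the article}
In \S2 we record what we need about $L(s,\pi)$. In \S3 we evaluate means of products of sums over primes, and in \S4 we deduce Proposition \ref{admissible}. Theorem \ref{atoms} is proved in \S5 and Theorem \ref{large} in \S6.

\section{Properties of automorphic $L$-functions}

General references for this section are \cite[Chapter 5]{IK} and \cite[\S2]{RS}. Let $q_\pi$ be the conductor of $\pi$, and write $-L'/L(s,\pi)=\sum_l\Lambda_\pi(l)l^{-s}$, where $\Lambda_\pi(l)=\Lambda(l)a_\pi(l)$. By \cite{LRS,MS},
\begin{equation}\label{lrs}
|a_\pi(l)|\le n\,l^{\frac12-\frac1{n^2+1}},
\end{equation}
and the gamma factor has no pole with $\Re(s)>\frac12-\frac1{n^2+1}$. The zeros satisfy $|\Im(\gamma)|\le\frac12$ and $m_{\bar\gamma}=m_\gamma$. The number of zeros with $|\Re(\gamma)-x|\le1$, counted with multiplicity, is $O(\log(q_\pi(|x|+2)))$.

\begin{lemma}\label{rankin}
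We have
\begin{equation}\label{rs}
\sum_{l\le x}\frac{|\Lambda_\pi(l)|^2}{l}\sim\frac12\log^2x .
\end{equation}
The numbers $b_p=\sum_{k\ge1}|\Lambda_\pi(p^k)|p^{-k/2}$ satisfy $\sum_pb_p^2p^{-\varepsilon}<\infty$ for every $\varepsilon>0$, and $\sum_pb_p^3<\infty$.
\end{lemma}

\begin{proof}
The asymptotic \eqref{rs} is obtained in \cite{RS} under Hypothesis H, which Jiang \cite{Ji} has since proved by means of a power sieve. We need much less than Hypothesis H, and a simple sieve of the same kind suffices.

By Rankin--Selberg theory \cite{JS}, $L(s,(\pi\otimes\chi)\times\tilde\pi)$ has a simple pole at $s=1$ if $\pi\otimes\chi\simeq\pi$, and is holomorphic there otherwise. Karamata's theorem gives $\sum_{l\le x}\Lambda(l)|a_\pi(l)|^2/l\sim\log x$. Fix $k\ge2$. Let $q$ be a product of $j$ distinct primes that are $1$ modulo $k$ and do not divide $q_\pi$, and consider the $k^j$ characters modulo $q$ of order dividing $k$. Their sum is non-negative, and it equals $k^j$ at $k$th powers prime to $q$. Only the principal one fixes $\pi$, since the others introduce ramification. Adding the logarithmic derivatives of the Rankin--Selberg $L$-functions, we find that
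\[
\limsup_{\sigma\to1^+}\,(\sigma-1)\sum_p\frac{|a_\pi(p^k)|^2\log p}{p^{k\sigma}}\le k^{-j}.
\]
As $j$ is arbitrary, the $k$th powers contribute $o(\log x)$ to the sum over $l\le x$. The powers with $k>n^2+1$ contribute $O(1)$ in total, by \eqref{lrs}. Partial summation now gives \eqref{rs}.

The terms of $b_p$ with $k>n^2+1$ are $O(p^{-1}\log p)$ in total, so \eqref{rs} implies that $\sum b_p^2p^{-\varepsilon}$ converges. Finally $b_p\ll p^{-1/(2n^2+2)}$ by \eqref{lrs}, so $\sum b_p^3$ converges.
\end{proof}

We use the explicit formula in the following form \cite[Proposition 2.1]{RS}. If $g$ is entire and $\widehat g\in C_c^\infty(\R)$ is supported in $|\xi|\le\frac1{2\pi}\log y$, then
\begin{equation}\label{explicit}
\sum_\gamma m_\gamma g(\gamma)=\int_\R g(x)\Big(\Omega(x)-\frac1\pi\Re\sum_{l\le y}\frac{\Lambda_\pi(l)}{l^{1/2+ix}}\Big)dx .
\end{equation}
Here $\Omega(x)=\frac1{2\pi}\log\big(q_\pi(|x|+2)^n\big)+O(1)$, with a constant depending only on the archimedean component of $\pi$.

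For a bounded function $h$ of compact support, put
\[
S_h(t,\chi)=\frac1{\log X}\sum_l\frac{\Lambda_\pi(l)\chi(l)}{l^{1/2+it}}\,h\Big(\frac{\log l}{\log X}\Big).
\]
We omit $\chi$ when it is trivial. If $\chi$ has modulus $q$, then $\Lambda_\pi(l)\chi(l)=\Lambda_{\pi\otimes\chi^*}(l)$ for $(l,qq_\pi)=1$. By \eqref{lrs}, replacing one by the other changes $S_h$ by $O(1/\log X)$ for each prime dividing $qq_\pi$. This is $o(1)$ in total when $q\le X^{O(1)}$. If $\chi^*$ has conductor $f$, and $f_1$ is the largest divisor of $f$ prime to $q_\pi$, then by \cite{BH}
\begin{equation}\label{conductor}
f_1^n\le q_{\pi\otimes\chi^*}\le q_\pi f^n .
\end{equation}

\begin{lemma}\label{grh}
Assume GRH for all Dirichlet twists of $\pi$, and let $h\in C_c^\infty(\R)$. Then $S_h(t,\chi)\ll(X(1+|t|))^\varepsilon$ for all real $t$ and all $\chi$ of modulus at most $X^2$.
\end{lemma}

\begin{proof}
Let $\tilde h(s)=\int h(y)X^{sy}dy$. By Mellin inversion,
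\[
S_h(t,\chi)=-\frac1{2\pi i}\int_{(2)}\frac{L'}{L}\big(\tfrac12+it+s,\pi\otimes\chi^*\big)\tilde h(s)\,ds+o(1).
\]
Move the contour to $\Re(s)=\varepsilon$. On this line the logarithmic derivative is $O(\log(X(2+|t|+|s|)))$, and $\int|\tilde h(s)|(1+|s|)\,|ds|\ll X^{O(\varepsilon)}$.
\end{proof}

\section{Some mean-value estimates}

Let $h_1,\dots,h_j$ and $h'_1,\dots,h'_{j'}$ be bounded, piecewise continuous functions of compact support, and write
\[
U=\prod_{i\le j}S_{h_i}(t,\chi)=\sum_l\frac{u(l)\chi(l)}{l^{it}},\qquad
U'=\prod_{i\le j'}S_{h'_i}(t,\chi)=\sum_l\frac{u'(l)\chi(l)}{l^{it}} .
\]

\begin{lemma}\label{diagonal}
As $X\to\infty$, the sum $\sum_lu(l)\overline{u'(l)}$ tends to $0$ if $j\ne j'$, and to
\[
\sum_{\sigma\in\mathfrak{S}_j}\prod_{i\le j}\int_0^\infty\xi\,h_i(\xi)\overline{h'_{\sigma(i)}(\xi)}\,d\xi
\]
if $j=j'$. Moreover $\sum_l|u(l)u'(l)|\sum_{p\mid l}p^{-1}\to0$.
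\end{lemma}

\begin{proof}
We are summing over prime powers with $l_1\cdots l_j=l'_1\cdots l'_{j'}$. Group the variables into blocks according to the underlying prime. No block is a singleton, and a block of size two has the form $l_i=l'_{i'}$. Summed in absolute value, a block of size two gives $O(1)$ by \eqref{rs}, and a larger block gives $O((\log X)^{-3}\sum b_p^3)=o(1)$. Thus only the pairings survive. The same bound allows us to drop the condition that different pairs belong to different primes, and then \eqref{rs} evaluates each pair. For the last assertion, note that a block of size two carrying an extra factor $1/p$ gives $O((\log X)^{-2}\sum b_p^2/p)=o(1)$.
\end{proof}

\begin{lemma}\label{orthogonality}
Suppose that the functions $h_i$ and $h_i'$ are smooth and are supported in $[-c_i,c_i]$ and $[-c'_i,c'_i]$, where $\sum c_i+\sum c'_i=2-2\eta<2$. Under the hypotheses of Proposition \ref{admissible},
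\[
\E\,U\overline{U'}=\sum_lu(l)\overline{u'(l)}+o(1).
\]
This holds uniformly when $t$ is translated by a bounded amount.
\end{lemma}

\begin{proof}
Only terms $u(l)\overline{u'(l')}$ with $ll'\le X^{2-2\eta}$ occur. In setting (I) such a term carries the factor $\widehat w(\frac T{2\pi}\log\frac l{l'})$. When $l\ne l'$ we have $|\log(l/l')|\gg T^{\eta-1}$, so this factor vanishes for large $T$.

In setting (II), let $Z=\sum_qV(q/Q)\asymp Q$. Then
\[
\E\,U\overline{U'}=\frac1Z\sum_{l,l'}u(l)\overline{u'(l')}\,\widehat w\Big(\frac{\log(l/l')}{2\pi}\Big)\sum_{\substack{q\mid l-l'\\(q,l)=1}}V\Big(\frac qQ\Big).
\]
For $l=l'$ the inner sum is $Z(1+O(\sum_{p\mid l}1/p))$. By Lemma \ref{diagonal} these terms give the main term.

In the other terms $l\asymp l'\ll X^{1-\eta}$, so that $|l-l'|=qk$ with $1\le k\ll Q^{1-2\eta}$. Removing the condition $(q,l)=1$ by M\"obius inversion, we see that they contribute
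\begin{equation}\label{off}
\frac1Z\sum_{k\ll Q^{1-2\eta}}\ \sum_{a\le Q}\mu(a)\sum_{\substack{a\mid l\\ l\equiv l'\bmod ak}}u(l)\overline{u'(l')}\,\widehat w\Big(\frac{\log(l/l')}{2\pi}\Big)V\Big(\frac{|l-l'|}{kQ}\Big).
\end{equation}
Localize smoothly to one of $O(\log X)$ ranges $l\asymp M$, where $kQ\ll M\ll X$. The weight is then a smooth function of $\log(l/M)$ and $\frac M{kQ}\log(l/l')$ with bounded support and bounded derivatives. Fourier inversion expresses it as a superposition of the functions $l^{-i\tau}l'^{\,i\tau'}$. The total mass is $O(1)$, and it decays rapidly once $|\tau|+|\tau'|>X$.

Next put $(l/a,k)=b$, $l=abm$, and $l'=abm'$. The congruence says that $m$ and $m'$ lie in the same reduced class modulo $k/b$. We detect this by averaging over the characters $\psi$ modulo $k/b$. This leaves the product of
\begin{equation}\label{twistedsum}
\sum_mu(abm)\psi(m)m^{-i\tau}
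\end{equation}
and a similar sum with $u'$. The sum \eqref{twistedsum} vanishes unless $ab$ has at most $j$ distinct prime factors. To bound it, specify which of the variables $l_1,\dots,l_j$ are powers of primes dividing $ab$. Every prime factor of $a$ occurs among these variables, so summing them in absolute value gives $O(\prod_{p\mid a}b_p)$. Each remaining variable is free and gives a factor $S_{h_i}(\tau,\psi\psi_0)$, where $\psi_0$ is principal modulo $ab$. By Lemma \ref{grh}, the sum \eqref{twistedsum} is $\ll(X(1+|\tau|))^\varepsilon\prod_{p\mid a}b_p$.

By Lemma \ref{rankin}, the sum of $\prod_{p\mid a}b_p^2$ over the relevant $a$ is at most $(1+\sum_{p\le Q}b_p^2)^j\ll X^\varepsilon$. Hence \eqref{off} is $\ll Q^{-2\eta}X^{O(\varepsilon)}=o(1)$. A bounded translation of $t$ multiplies $\widehat w$ by a function with bounded derivatives that equals $1$ at the origin, and this affects none of the estimates.
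\end{proof}

In \S6 we also use two classical estimates, from \cite[Corollary 3]{MV} and \cite[Theorem 7.3]{Mo1}. Let $F(x)=\sum_{l\le y}a_ll^{-ix}$ with $y\le T$. Then
\begin{equation}\label{mv}
\int_I|F(x)|^2dx=(T+O(y))\sum|a_l|^2
\end{equation}
for every interval $I$ of length $T$. If the points of $\Gamma\subset[T,2T]$ are at least $1/\log T$ apart, then
\begin{equation}\label{discrete}
\sum_{x\in\Gamma}|F(x)|^2\ll T\log T\sum|a_l|^2 .
\end{equation}

\section{Proof of Proposition \ref{admissible}}

Let $\lambda=n$ in setting (I) and $\lambda=n/2$ in setting (II). Let $\phi$ be real with $\widehat\phi\in C_c^\infty(\R)$. Applying \eqref{explicit} to $\pi\otimes\chi^*$ with $g(x)=\phi((x-t)\Lc)$, we obtain
\begin{equation}\label{linear}
\nu(\phi)-\lambda\widehat\phi(0)=-2\Re\,S_{\widehat\phi}(t,\chi)+\mathcal{E}_\phi .
\end{equation}
In the two settings, respectively, we have
\[
\mathcal{E}_\phi\ll\frac{1+|\log((|t|+2)/T)|}{\log T}
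\quad\text{and}\quad
\mathcal{E}_\phi\ll\frac{\log(Q/f_1)+\log(|t|+2)}{\log Q}+o(1),
\]
the latter by \eqref{conductor}. By \eqref{prob}, the probability that $f_1<Q^{1-\eta}$ tends to $0$ for each $\eta>0$. So in both settings $\E|\mathcal{E}_\phi|^r\to0$ for every $r$.

To prove (A1) we may suppose that $r$ is even. Take a function $\phi\ge0$ that majorizes the indicator function of $[0,1]$ and has $\widehat\phi$ supported in $[-1/r,1/r]$. By \eqref{linear} and Lemmas \ref{diagonal} and \ref{orthogonality}, we have $\E\,\nu(\phi)^r\ll1$. Translating $\phi$ by $x$ amounts to translating $t$ by $x/\Lc$, so this proves (A1) for $|x|\le\log X$. For larger $|x|$ it follows from the trivial bound $\nu([x,x+1])\ll\log(X(|t|+|x|+2))$.

By (A1), the left-hand side of \eqref{linear} has bounded moments of every order. H\"older's inequality therefore allows us to omit the terms $\mathcal{E}_{\phi_i}$ when we evaluate the expectation in (A2). Expand the product of the factors $-S_{\widehat\phi_i}-\overline{S_{\widehat\phi_i}}$ and apply Lemmas \ref{diagonal} and \ref{orthogonality}. The limit is a sum over pairings, in which the pair $\{i,j\}$ contributes
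\[
\int_0^\infty\xi\,\big(\widehat\phi_i(\xi)\widehat\phi_j(-\xi)+\widehat\phi_i(-\xi)\widehat\phi_j(\xi)\big)\,d\xi .
\]
This is (A2). \qed

\section{Proof of Theorem \ref{atoms}}

Let $G$ be the real, centered, stationary Gaussian process with
\[
\E\,G(x)G(y)=\int_{-2}^2|\xi|\,e((x-y)\xi)\,d\xi .
\]

\begin{lemma}\label{transfer}
Let $\nu$ be admissible of density $\lambda$, and let $\Phi$ be a Schwartz function on $\R^r$. Then $\limsup\E\int|\Phi|\,d\nu^{\otimes r}$ is bounded in terms of $\Phi$ and $\lambda$ alone. If $\widehat\Phi$ is supported in a compact subset of $\{\sum|\xi_i|<2\}$, then
\[
\lim_{X\to\infty}\E\int\Phi\,d\nu^{\otimes r}=\E\int_{\R^r}\Phi(x_1,\dots,x_r)\prod_{i=1}^r\big(\lambda+G(x_i)\big)\,dx_i .
\]
\end{lemma}

\begin{proof}
Using a majorant as in \S4, we see from (A2) that $\limsup\E\,\nu([x,x+1])^r$ is bounded in terms of $r$ and $\lambda$ for each fixed $x$. Dissect $\R^r$ into unit cubes and apply H\"older's inequality. The first assertion follows, since (A1) provides dominated convergence.

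The same dissection shows that the functionals $\Phi\mapsto\E\int\Phi\,d\nu^{\otimes r}$ are equicontinuous on the Schwartz space. For products $\phi_1(x_1)\cdots\phi_r(x_r)$ as in (A2), the second assertion is (A2) together with Wick's formula. By a partition of unity, we may assume in general that $\widehat\Phi$ is supported in a box $\prod(-c_i,c_i)$ with $\sum c_i<2$. Expanding $\widehat\Phi$ in a Fourier series on this box, and multiplying by a product of cutoffs, exhibits $\Phi$ as a Schwartz limit of linear combinations of such products.
\end{proof}

\subsection{The kernel}
Let $\varepsilon>0$ be small. Let $\beta$ be smooth and supported in $[\varepsilon,2]$, with $0\le\beta\le1$ and $\beta=1$ on $[2\varepsilon,1]$. Let $W\ge0$ be a Schwartz function with $\int W=1$ and $\widehat W$ supported in $[-\varepsilon,\varepsilon]$. Put
\[
k(x)=\int\frac{\beta(\xi)}{\xi}e(x\xi)\,d\xi,\qquad g(x)=\int\beta(a)\,e\big(x(a-\tfrac12)\big)\,da ,
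\]
and define
\[
Y(u)=-\frac1\lambda\int k(z-u)\,d\nu(z),\qquad
A(x,y)=\sum_{j\ge0}\frac1{j!}\int Y(u)^jg(x-u)g(y-u)\,du .
\]
Thus $e^{Y}$ plays the part of the $\lambda$th root of the $L$-function, with the primes below $X^\varepsilon$ removed.

The $j$th term of $A$ is a constant times the integral against $\nu^{\otimes j}$ of
\[
\Phi_j(x,y,z_1,\dots,z_j)=\int g(x-u)g(y-u)\prod_{i\le j}k(z_i-u)\,du .
\]
This function is a superposition of the exponentials $e\big(x(a-\frac12)+y(b-\frac12)+\sum z_i\xi_i\big)$ with
\begin{equation}\label{simplex}
a,\ b,\ \xi_i\ge\varepsilon\quad\text{and}\quad a+b+\xi_1+\dots+\xi_j=1 .
\end{equation}
In particular it vanishes for $j>1/\varepsilon$, so the sum defining $A$ is finite. We shall compare
\begin{align*}
I_1&=\lim_{X\to\infty}\E\int W(x)|A(x,x)|^2\,d\nu(x),\\
I_2&=\lim_{X\to\infty}\E\iint W(x)|A(x,y)|^2\,d\nu(x)\,d\nu(y).
\end{align*}
Each function $W(x)\Phi_j(x,y,\mathbf z)\overline{\Phi_{j'}(x,y,\mathbf z')}$ is a Schwartz function. By \eqref{simplex}, the absolute values of its frequencies add up to at most
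\begin{multline*}
(1-a-b)+(1-a'-b')+|a-a'|+|b-b'|+\varepsilon\\
=2-2\min(a,a')-2\min(b,b')+\varepsilon\le2-3\varepsilon .
\end{multline*}
The same is true after setting $y=x$. By Lemma \ref{transfer}, the limits $I_1$ and $I_2$ exist and may be computed with $(\lambda+G(x))\,dx$ in place of $d\nu(x)$.

\subsection{Evaluation of the two means}
Put $\theta=\lambda^{-2}$. Let $\omega$ be the convolution exponential of the measure $\theta\beta(\xi)^2\xi^{-1}d\xi$; it is a finite positive measure on $[0,\infty)$. For real $B\in C_c^\infty(\R)$, write
\[
\Dc B=\lambda B^2-\frac2\lambda\,B\cdot(\beta*B).
\]

\begin{lemma}\label{evaluation}
We have $I_i=\int\Psi_i(1-s)\,d\omega(s)$ for $i=1,2$, where $\Psi_1=\Dc(\beta*\beta)$ and
\[
\Psi_2(\sigma)=(\Dc\beta*\Dc\beta)(\sigma)+\iint|a-a'|\,\beta(a)\beta(\sigma-a)\beta(a')\beta(\sigma-a')\,da\,da' .
\]
\end{lemma}

\begin{proof}
We work with $G$. Since $\int k=0$, the process $Y$ is now centered Gaussian, and $A(x,y)=\int e^{Y(u)}g(x-u)g(y-u)\,du$. As $\beta$ is supported on the positive axis, $\E\,Y(u)Y(u')=0$. Also
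\[
\E\,Y(u)\overline{Y(0)}=\theta\int\frac{\beta(\xi)^2}{\xi}e(-u\xi)\,d\xi,\qquad
\E\,Y(u)G(x)=-\frac1\lambda\int\beta(\xi)e((x-u)\xi)\,d\xi .
\]
Put $Z=Y(v)+\overline{Y(0)}$. The usual formulae for Gaussian variables give $\E\,e^Z=\widehat\omega(v)$ and
\begin{align*}
\E\,e^Z(\lambda+G(x))&=\widehat\omega(v)M(x),\\
\E\,e^Z(\lambda+G(x))(\lambda+G(y))&=\widehat\omega(v)\big(M(x)M(y)+\E\,G(x)G(y)\big),
\end{align*}
where
\[
M(x)=\lambda-\frac1\lambda\int\beta(\xi)\big(e((x-v)\xi)+e(-x\xi)\big)\,d\xi .
\]
Write $|A|^2$ as an integral over $u$ and $u'$. Apart from $W$, the expected integrand is invariant under simultaneous translation of all the variables. We may therefore delete $W$ and set $u=v$, $u'=0$. With $g_v(x)=g(x-v)\overline{g(x)}$, this gives
\begin{align*}
I_1&=\int\widehat\omega(v)\int g_v(x)^2M(x)\,dx\,dv,\\
I_2&=\int\widehat\omega(v)\Big\{\Big(\int g_v(x)M(x)\,dx\Big)^2+\int_{-2}^2|\xi|\,\widehat{g_v}(-\xi)\widehat{g_v}(\xi)\,d\xi\Big\}dv .
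\end{align*}
If $\check B(x)=\int B(a)e(xa)\,da$, then Plancherel's theorem gives
\[
\int\check B(x-v)\overline{\check B(x)}M(x)\,dx=\widehat{\Dc B}(v).
\]
Taking $B=\beta$ and $B=\beta*\beta$, we obtain
\[
\int g_vM\,dx=e(v/2)\,\widehat{\Dc\beta}(v),\qquad\int g_v^2M\,dx=e(v)\,\widehat{\Psi_1}(v).
\]
Similarly $\widehat{g_v}(\xi)=e(v/2)\int\beta(a)\beta(a-\xi)e(-va)\,da$, which vanishes for $|\xi|\ge2$. Hence the expression in braces is $e(v)\widehat{\Psi_2}(v)$. The lemma follows by Fourier inversion.
\end{proof}

\begin{lemma}\label{sign}
If $\lambda>1$ and $\varepsilon$ is sufficiently small, then $I_2<\lambda I_1$.
\end{lemma}

\begin{proof}
The functions $\Psi_i$ vanish on $(-\infty,0]$, so only the restriction of $\omega$ to $[0,1]$ matters. As $\varepsilon\to0$ we have, uniformly for $0\le\sigma\le1$,
\begin{align*}
\Psi_1(\sigma)&\to\lambda\sigma^2-\frac{\sigma^3}\lambda,\\
\Psi_2(\sigma)&\to\int_0^\sigma\Big(\lambda-\frac{2a}\lambda\Big)\Big(\lambda-\frac{2(\sigma-a)}\lambda\Big)da+\frac{\sigma^3}3
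=\lambda^2\sigma-2\sigma^2+\frac{2\theta+1}3\sigma^3 .
\end{align*}
Therefore
\[
\Psi_2(\sigma)-\lambda\Psi_1(\sigma)\to\lambda^2\sigma-(\lambda^2+2)\sigma^2+\frac{2\theta+4}3\sigma^3 .
\]

The restriction of $\omega$ to $[0,1]$ is unchanged if, in its definition, we set $\beta=1$ on $[1,\infty)$. The Laplace transform of the resulting measure is
\[
Z_\varepsilon(y)=\exp\Big(\theta\int_0^\infty\beta(\xi)^2e^{-y\xi}\,\frac{d\xi}\xi\Big),
\]
and $Z_\varepsilon(y)/Z_\varepsilon(1)\to y^{-\theta}$ by Frullani's integral. By the continuity theorem for Laplace transforms, $\omega/Z_\varepsilon(1)$ converges weakly on $[0,1]$ to $s^{\theta-1}ds/\Gamma(\theta)$. The integral of $(1-s)^j$ against this limit is $j!/\Gamma(\theta+j+1)$. Since $\lambda^2\theta=1$, we conclude that
\begin{equation}\label{negative}
\begin{split}
\lim_{\varepsilon\to0}\frac{I_2-\lambda I_1}{Z_\varepsilon(1)}
&=\frac{\lambda^2(\theta+2)(\theta+3)-2(\lambda^2+2)(\theta+3)+4\theta+8}{\Gamma(\theta+4)}\\
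&=-\frac{1-\lambda^{-2}}{\Gamma(4+\lambda^{-2})}<0 .
\end{split}
\end{equation}
This proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{atoms}]
Fix $\varepsilon$, $\beta$, and $W$, depending only on $\lambda$, so that Lemma \ref{sign} holds. Write $m_x=\nu(\{x\})$. In $I_2$ we keep only the terms with $x=y$. This gives
\begin{align*}
\lambda I_1-I_2-o(1)&\le\E\sum_xW(x)\,m_x(\lambda-m_x)|A(x,x)|^2\\
&\le\lambda\Big(\E\sum_{m_x<\lambda}W(x)m_x\Big)^{1/2}\Big(\E\int W(x)|A(x,x)|^4\,d\nu(x)\Big)^{1/2}.
\end{align*}
By the first assertion of Lemma \ref{transfer}, the upper limit of the last factor is bounded in terms of $\lambda$. The number $\lambda I_1-I_2$ is positive and depends only on $\lambda$. The theorem follows.
\end{proof}

\section{Proof of Theorem \ref{large}}

In this section all implied constants are absolute. The height $T$ is large in terms of $\pi$ and of the parameters $\delta$ and $\varepsilon$ below. Put
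\[
X=T^{1-1/n^2},\qquad K=T\Lc,\qquad\lambda=\frac{n\log T}{\log X}=n+O(1/n).
\]
The zeros with $T\le\Re(\gamma)\le2T$ then have total multiplicity $(\lambda+o(1))K$. We also write
\[
\Delta(x)=\Big(\frac{\sin\pi\Lc x}{\pi\Lc x}\Big)^2,\qquad
D(x)=-\frac2{\log X}\,\Re\sum_{l\le X}\frac{\Lambda_\pi(l)}{l^{1/2+ix}}\Big(1-\frac{\log l}{\log X}\Big).
\]
A set of real numbers is called \emph{spaced} if its points are at least $1/(2\Lc)$ apart.

If almost all zeros had multiplicity at least $n$, most of them would form a set resembling an arithmetic progression, on which $D$ is almost non-negative. We first show that there is no such set.

\begin{lemma}\label{noset}
There is an absolute constant $\delta_0>0$ such that, for $\delta=\delta_0$ and large $T$, no spaced set $\Gamma\subset[T,2T]$ satisfies
\begin{equation}\label{three}
|\Gamma|\ge(1-\delta)K,\qquad\sum_{\substack{x,y\in\Gamma\\x\ne y}}\Delta(x-y)\le\delta K,\qquad\sum_{x\in\Gamma}\max(-D(x),0)\le\delta K .
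\end{equation}
\end{lemma}

\begin{proof}
Suppose that \eqref{three} holds with $\delta$ small, and write $\langle F\rangle=K^{-1}\sum_{x\in\Gamma}F(x)$. Let $\sigma$ be the counting measure of $\Gamma$ minus the measure $\Lc\,dx$ on $[T,2T]$. Since $\Lc\int\Delta=1$ and $\Gamma$ is spaced,
\begin{equation}\label{sigma}
\begin{split}
\int_{-1}^1(1-|\xi|)\,|\widehat\sigma(\Lc\xi)|^2d\xi&=\iint\Delta(x-y)\,d\sigma(x)\,d\sigma(y)\\
&\le(|\Gamma|+\delta K)-2|\Gamma|+K+o(K)\le3\delta K .
\end{split}
\end{equation}

Let $0<\varepsilon\le\frac13$. Write $D=D_1+D_2$, where $D_1$ consists of the terms with $l\le X^{1-2\varepsilon}$. Let $Y=-2\Re\,S_h$, where $h$ is the indicator function of $[0,\varepsilon]$. By \eqref{discrete} and Lemma \ref{diagonal},
\[
\langle D^2\rangle\ll1,\qquad\langle D_2^2\rangle\ll\varepsilon^3,\qquad\langle Y^2\rangle\ll\varepsilon^2,\qquad\langle Y^4\rangle\ll1 .
\]

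Let $F$ be $D_1$ or $D_1Y$. Its frequencies lie in $[-(1-\varepsilon)\Lc,(1-\varepsilon)\Lc]$, and $|F|\ll T$. By \eqref{mv} and Lemma \ref{diagonal}, its mean square on any interval of length $T$ is $O(1)$. Fix a Schwartz function $\phi\ge0$ with $\int\phi=1$ and $\widehat\phi$ supported in $[-1,1]$, and put $F_1(x)=F(x)\int_0^{3T}\phi(x-t)\,dt$. Then $\int F\,d\sigma=\int F_1\,d\sigma+o(1)$ and $\int F_1^2\,dx\ll T$, while $\widehat{F_1}$ is supported in $|\xi|\le(1-\varepsilon/2)\Lc$. Plancherel's theorem, Cauchy's inequality, and \eqref{sigma} now give
\[
\langle F\rangle=\frac1T\int_T^{2T}F(x)\,dx+O\big((\delta/\varepsilon)^{1/2}\big).
\]
We evaluate the integral by \eqref{mv}, polarization, and Lemma \ref{diagonal}, and we restore $D_2$ by Cauchy's inequality. The result is
\begin{align}
\langle D\rangle&\ll(\delta/\varepsilon)^{1/2}+\varepsilon^{3/2},\label{meanD}\\
\langle DY\rangle&=2\int_0^\varepsilon\xi(1-\xi)\,d\xi+O\big((\delta/\varepsilon)^{1/2}+\varepsilon^{5/2}\big).\label{meanDY}
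\end{align}
Taking $\varepsilon=\delta^{1/4}$ in \eqref{meanD} and using the third condition in \eqref{three}, we get $\langle|D|\rangle\ll\delta^{3/8}$. Hence, for every $\varepsilon$,
\[
|\langle DY\rangle|\le\langle|D|\rangle^{1/2}\langle D^2\rangle^{1/4}\langle Y^4\rangle^{1/4}\ll\delta^{3/16}.
\]
The main term in \eqref{meanDY} is at least $\varepsilon^2/2$. We reach a contradiction by choosing first $\varepsilon$ and then $\delta$ to be small absolute constants.
\end{proof}

Next, following the idea of \cite{AF}, we attach a Hermitian operator to the zeros. We work on $L^2[-\frac12,\frac12]$, with inner product $(\cdot\,,\cdot)$, and $\|\cdot\|_2$ denotes the Hilbert--Schmidt norm. For complex $z$ let
\[
v_z(\xi)=e(\Lc z\xi),\qquad\Pi_zf=(f,v_{\bar z})\,v_z .
\]
The operator $\Pi_z$ has kernel $e(\Lc z(\xi-\eta))$, trace $1$, adjoint $\Pi_{\bar z}$, and trace norm at most $X^{|\Im(z)|}$. For real $x$ and $y$ we have $\tr\Pi_x\Pi_y=(\Pi_xv_y,v_y)=\Delta(x-y)$. With $\phi$ as above, put $U(z)=\int_T^{2T}\phi(z-t)\,dt$ and
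\[
H=\sum_\gamma m_\gamma U(\gamma)\Pi_\gamma,\qquad J=\Lc\int_\R U(x)\Pi_x\,dx .
\]
Both operators are Hermitian. Since $\Lc\int\Pi_x\,dx$ is the identity, $0\le J\le1$. Also $\tr J=K$, and $\tr J^2=\Lc^2\iint U(x)U(y)\Delta(x-y)\,dx\,dy=K+o(K)$. Let $I=[T+T^{3/4},2T-T^{3/4}]$.

\begin{lemma}\label{operator}
We have $H=\lambda J+Z$ with $\|Z\|_2^2\ll K$. Moreover $(Hv_y,v_y)=\lambda+D(y)+o(1)$ uniformly for $y\in I$.
\end{lemma}

\begin{proof}
Applying \eqref{explicit} to the kernel of $H$, we find that
\[
H=\int U(x)\big(\Omega(x)+\Lc D^*(x)\big)\Pi_x\,dx,\qquad D^*(x)=-\frac2{\log X}\,\Re\sum_{l\le T}\frac{\Lambda_\pi(l)}{l^{1/2+ix}} .
\]
Thus $Z=\int u(x)\Pi_x\,dx$ with $u=U\cdot(\Omega-\lambda\Lc+\Lc D^*)$. Here $\Omega(x)-\lambda\Lc=o(\Lc)$ for $x\asymp T$. By Plancherel's theorem, \eqref{mv}, and \eqref{rs},
\[
\|Z\|_2^2=\int_{-1}^1(1-|\xi|)\,|\widehat u(\Lc\xi)|^2d\xi\le\frac1\Lc\int u(x)^2dx\ll K .
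\]
Next, $(Hv_y,v_y)=\int U(x)(\Omega(x)+\Lc D^*(x))\Delta(x-y)\,dx$. Since $D^*\ll T^{1/2}$ and $y\in I$, we may replace $U$ by $1$ with an error $o(1)$. The second assertion follows, because $\Lc\widehat\Delta(\Lc\xi)=\max(1-|\xi|,0)$.
\end{proof}

Let $\Gamma_0$ be the set of real $\gamma\in I$ with $m_\gamma\ge n$, and put $P=\sum_{\gamma\in\Gamma_0}m_\gamma\Pi_\gamma$. Let $R$ be the part of $H$ coming from all other zeros with $T-T^{3/4}\le\Re(\gamma)\le2T+T^{3/4}$. The function $\phi$ decays rapidly in horizontal strips, and only $o(K)$ zeros lie within $T^{3/4}$ of the heights $T$ and $2T$. Hence
\begin{equation}\label{split}
H=P+R+E,\qquad\tr R\ge-o(K),
\end{equation}
where $E$ has trace norm $o(1)$. Write $R=R_+-R_-$ for the decomposition of $R$ into its positive and negative parts.

\begin{lemma}\label{structure}
Let $\delta>0$ be small and let $n\ge1/\delta$. Consider the zeros with $T\le\Re(\gamma)\le2T$ and $m_\gamma<n$. Suppose that either
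\begin{enumerate}
\item[\textup{(i)}] there are at most $\delta K/n$ distinct such zeros, or
\item[\textup{(ii)}] GRH holds and their total multiplicity is at most $\delta nK$.
\end{enumerate}
Then $\tr R_-\ll\delta K$, and $\Gamma_0$ has a spaced subset $\Gamma$ with $|\Gamma|\ge K-O(\delta K)$.
\end{lemma}

\begin{proof}
Assume (i). Let $N_0=|\Gamma_0|$ and $N_2=\sum_{\gamma\in\Gamma_0}(m_\gamma-n)$. Let $N_1$ be the number of pairs $\{\gamma,\bar\gamma\}$ of non-real zeros with $\Re(\gamma)\in I$ and $m_\gamma\ge n$. Counting multiplicities, we have
\begin{equation}\label{count}
N_0+2N_1+N_2/n\le K+O(K/n^2).
\end{equation}
A conjugate pair contributes to $R$ an operator of the form $a\Pi_\gamma+\bar a\Pi_\gamma^*$. Its quadratic form vanishes on the orthogonal complement of $v_\gamma$, so it has at most one positive eigenvalue. Thus $R$ has at most $N_1+O(\delta K/n)$ positive eigenvalues.

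Since $\tr(J-J^2)=o(K)$, the operator $J$ has at least $K-o(K)$ eigenvalues $\ge\frac9{10}$. By Lemma \ref{operator}, $Z$ has $O(K/n^2)$ eigenvalues below $-n/10$. Intersecting the corresponding subspaces, we see that the quadratic form of $P=\lambda J+Z-R-E$ satisfies
\begin{equation}\label{subspace}
P\ge\tfrac34n\quad\text{on a subspace of dimension at least }K-N_1-O(\delta K/n).
\end{equation}
This dimension cannot exceed $N_0$, which bounds the rank of $P$. Comparing with \eqref{count}, we obtain
\[
N_1\ll\delta K/n,\qquad N_2\ll\delta K,\qquad N_0=K+O(\delta K/n).
\]
In particular $R_+$ has rank $r\ll\delta K/n$. Since $R\le\lambda J+Z-E$, taking the trace over the range of $R_+$ gives
\[
\tr R_+\le\lambda r+r^{1/2}\|Z\|_2+o(1)\ll\delta K .
\]
By \eqref{split}, it follows that $\tr R_-\ll\delta K$.

The operator $P-n\sum_{\gamma\in\Gamma_0}\Pi_\gamma$ has rank at most $N_2$. So by \eqref{subspace}, $\sum_{\gamma\in\Gamma_0}\Pi_\gamma$ has $N_0-O(\delta K)$ eigenvalues $\ge\frac34$. The Gram matrix of the vectors $v_\gamma$, $\gamma\in\Gamma_0$, has the same non-zero eigenvalues, and therefore only $O(\delta K)$ of its eigenvalues are below $\frac34$.

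Choose a maximal family of disjoint pairs in $\Gamma_0$ at distance less than $1/(2\Lc)$, and let $k$ be its size. For such a pair $(v_\gamma,v_{\gamma'})\ge2/\pi$. The normalized differences of the corresponding coordinate vectors are $k$ orthonormal vectors, on each of which the Gram form is at most $1-2/\pi<\frac38$. Hence the $k$ smallest eigenvalues add up to at most $\frac38k$. They also add up to at least $\frac34(k-O(\delta K))$, so $k\ll\delta K$. Deleting these pairs leaves the required set $\Gamma$.

\smallskip

Now assume (ii). Then $R\ge0$, so $R_-=0$ and $\|P\|_2\le\|P+R\|_2\le(n+O(1))K^{1/2}$. With all sums taken over $\Gamma_0$, this says that
\[
\sum_\gamma m_\gamma^2+\sum_{\gamma\ne\gamma'}m_\gamma m_{\gamma'}\Delta(\gamma-\gamma')\le(1+O(\delta))n^2K .
\]
On the other hand $\sum m_\gamma^2\ge n\sum m_\gamma\ge(1-2\delta)n^2K$. Hence $\sum_{\gamma\ne\gamma'}\Delta(\gamma-\gamma')\ll\delta K$, and
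\[
|\Gamma_0|\ge\Big(\sum m_\gamma\Big)^2\Big/\sum m_\gamma^2\ge K-O(\delta K).
\]
Only $O(\delta K)$ points of $\Gamma_0$ have a neighbor within $1/(2\Lc)$, and we delete them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{large}]
Let $\delta$ be a small absolute constant and let $n\ge1/\delta$. Since $K\asymp T\log T$, it suffices to show that neither hypothesis of Lemma \ref{structure} can hold for large $T$. Suppose that one of them holds, and let $\Gamma$ be the resulting set. By Lemma \ref{operator} and \eqref{split}, each $\gamma\in\Gamma$ satisfies
\[
\lambda+D(\gamma)+o(1)\ge n+n\sum_{\substack{\gamma'\in\Gamma\\\gamma'\ne\gamma}}\Delta(\gamma-\gamma')-(R_-v_\gamma,v_\gamma).
\]
As $\Gamma$ is spaced, the large sieve inequality \cite{MV} shows that $\sum_{\gamma\in\Gamma}\Pi_\gamma$ has operator norm $O(1)$. Hence $\sum_{\gamma\in\Gamma}(R_-v_\gamma,v_\gamma)\ll\tr R_-\ll\delta K$. Since $\lambda-n\ll\delta$, we deduce that
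\[
\sum_{\gamma\in\Gamma}\max(-D(\gamma),0)\ll\delta K .
\]
Also $\sum_{\gamma\in\Gamma}|D(\gamma)|\ll K$ by \eqref{discrete}, so the same inequality gives
\[
\sum_{\substack{\gamma,\gamma'\in\Gamma\\\gamma\ne\gamma'}}\Delta(\gamma-\gamma')\ll\frac Kn\le\delta K .
\]
Thus $\Gamma$ satisfies \eqref{three} with $O(\delta)$ in place of $\delta$. When $\delta$ is small enough this contradicts Lemma \ref{noset}, and the proof is complete.
\end{proof}

\end{document}
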